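# Sections of arithmetic fundamental groups of non-archimedean Banach algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a complete non-archimedean field of residue characteristic $p$. We prove that the **section conjecture** holds for the spectra of all geometrically connected Banach $K$-algebras **if and only if** $p>0$ and $\operatorname{cd}_p(K)\ge 2$. It then also holds for geometrically pro-$p$ fundamental groups. This covers **affinoids** and **formal germs** of any dimension, with arbitrary singularities. Over these fields, a splitting of the geometrically **two-step nilpotent** pro-$p$ fundamental group already produces a rational point. A splitting of the geometrically abelian fundamental group need not.

**Contents**

§0. Introduction/Main results
§1. Geometrically two-step nilpotent fundamental groups
§2. Differentials attached to a section
§3. Symbols of principal units
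§4. Rational points attached to sections
§5. Fields of small cohomological dimension

## §0. Introduction/Main results

Our starting point is Saïdi's study of local sections of fundamental groups of $p$-adic curves.

Let $k/\mathbb Q_p$ be a finite extension, $X$ a smooth affinoid $k$-curve or a formal germ of a $k$-curve, and $Y$ a compactification of $X$. Suppose that $\pi_1(X)\to G_k$ has a section $s$. Saïdi proves that $s$ lifts to the cuspidally abelian quotient of the absolute Galois group of $X$, and that $Y$ has index $1$. He also gives a criterion for $s$ to come from a point of $Y(k)$ ([Saïdi1], Theorems A, B, C). His Remark 3.4.2 points out that one would still need to know whether $s$ comes from a point of $X$ itself. In [Saïdi2] he shows that certain open annuli admit no section.

For proper hyperbolic curves over $k$, the section conjecture for the full fundamental group is proved in the recent preprint [OpenAI], which builds on [Koenigsmann] and [Pop-Stix]. This answers Questions A and B of [Saïdi1], which concern $\pi_1(Y)$. The geometrically pro-$p$ analogue for proper curves is false ([Hoshi]).

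Affinoids and formal germs are both spectra of Banach algebras, and these make sense over any complete field. We consider two questions.

**Question 1.** *Over which complete fields do the sections of the fundamental group of a Banach algebra correspond to its rational points?*

**Question 2.** *How much of the fundamental group is needed to produce a rational point?*

Let $K$ be complete for a non-trivial non-archimedean absolute value, with residue characteristic $p\ge0$. The answer to Question 1 is the condition

$$(*)\qquad p>0\quad\text{and}\quad \operatorname{cd}_p(G_K)\ge 2 .$$

It forces $\operatorname{char}K=0$ ([Serre1], II.2.2). It holds for finite extensions of $\mathbb Q_p$. More generally, it holds for discretely valued $K$ of mixed characteristic whose residue field is imperfect or has a separable extension of degree divisible by $p$. It also holds for the completion of $\mathbb C_p(t_1,t_2)$ for the Gauss norm.

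In Theorems A, B and C we assume $(*)$. We let $A$ be **any** commutative Banach $K$-algebra such that $X=\operatorname{Spec}A$ is geometrically connected. Our main result is the following (cf. Corollary 4.4).

**Theorem A (The section conjecture for Banach algebras).** *The map $x\mapsto s_x$ is a **bijection** from $X(K)$ to the set of conjugacy classes of sections of $\pi_1(X)\to G_K$. The same holds for the geometrically pro-$\Sigma$ quotient of $\pi_1(X)$, for every set of primes $\Sigma$ containing $p$.*

It has the following consequence (cf. Corollary 4.5).

**Theorem B (Lifting to the full absolute Galois group).** *Let $s$ be a section of $\pi_1(X)\to G_K$.*

*(i) If $A$ is a regular domain, then $s$ lifts to the absolute Galois group of $\operatorname{Frac}A$.*

*(ii) For every $K$-morphism from $X$ to a geometrically connected $K$-variety $Y$, the induced section of $\pi_1(Y)\to G_K$ is geometric.*

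In the setting of [Saïdi1], the cuspidally abelian lifting thus becomes a full lifting, and the divisor of degree $1$ on $Y$ becomes a rational point of $X$. The admissibility condition of Theorem C there always holds.

We turn to Question 2. Write $\pi_1(X)^{[c]}$ for the quotient of $\pi_1(X)$ in which the geometric fundamental group is replaced by its maximal pro-$p$ quotient of nilpotency class at most $c$ (cf. Theorem 4.1).

**Theorem C (Two-step nilpotent sections).** *There is a map $s\mapsto x(s)$ from sections of $\pi_1(X)^{[2]}\to G_K$ to $X(K)$, functorial in $A$, with $x(s_x)=x$. In particular, $X(K)\neq\emptyset$ **if and only if** $\pi_1(X)^{[2]}\to G_K$ splits.*

Class two cannot be lowered to class one, even for smooth affinoid curves over $\mathbb Q_p$ (Example 4.2). Theorem 4.3 gives a lifting criterion for a section of any intermediate quotient to be geometric.

Finally, the hypothesis on $K$ cannot be weakened (cf. Theorem 5.2).

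**Theorem D (Necessity of $(*)$).** *Assume that $(*)$ fails.*

*(i) For the circle $\operatorname{Sp}K\langle t,t^{-1}\rangle$, the map $x\mapsto s_x$ is not bijective.*

*(ii) If $p>0$ and $K$ is not separably closed, then some smooth geometrically connected affinoid $K$-curve has a **non-geometric** section.*

The proof of Theorem C runs as follows. A two-step nilpotent section evaluates units modulo $p^n$-th powers, compatibly with the Steinberg relation (§1). From this we build a module of differentials on which functions act almost as scalars (§2). Condition $(*)$ makes this module large (§3). The scalars then converge, as $n\to\infty$, to the values of the functions at a rational point (§4).

Several ideas come from earlier work. The map $a\,\mathrm{dlog}f\mapsto\{\exp(p^ca),f\}$ of §2 is a version of the exponential homomorphism of [Kurihara]; we prove what we need about it directly. The description of differentials by logarithmic generators goes back to [Bloch-Kato]. Two-step nilpotent obstructions to sections were introduced by Ellenberg, and [Wickelgren] proves a two-step nilpotent section conjecture over $\mathbb R$. A small metabelian quotient is used in [Pop] for the birational problem over $k$. The passage to neighbourhoods of a section in Theorem 4.3 follows [Tamagawa]. We use no known case of the section conjecture, birational or otherwise.

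### Notations

- $\mathcal O_L$ is the valuation ring of a valued field $L$, and $G_L$ its absolute Galois group. In mixed characteristic, $v$ is the valuation with $v(p)=1$. Finite extensions of $K$ are taken in a fixed algebraic closure $\bar K$.

- Banach algebras are commutative, with a non-archimedean submultiplicative norm such that $\|1\|=1$. Every $K$-algebra homomorphism $A\to K$ is bounded, and $X(K)$ is the set of these homomorphisms.

- Affinoid algebras are Banach algebras. So is $B[1/p]$ for a complete noetherian local ring $B$ which is flat and local over $\mathcal O_k$, because $B$ is $p$-adically complete. This includes the formal germs of [Saïdi1].

- A non-zero finite étale $A$-algebra is a finite projective $A$-module, hence a Banach algebra for the operator norm. Homomorphisms of such $A$-algebras are bounded.

- We put $\Pi=\pi_1(X)$ and $\Delta=\operatorname{Ker}(\Pi\to G_K)$. Sections are continuous and are considered up to conjugation by $\Delta$. A section is **geometric** if it is the section $s_x$ attached to some $x\in X(K)$.

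- For a profinite group $N$, we let $N^{(c)}$ be the kernel of the map to its maximal pro-$p$ quotient of class at most $c$. Thus $\Pi^{[c]}=\Pi/\Delta^{(c)}$.

- $K_2$ is Milnor's group, written additively. For a field $L$ of characteristic $0$, the cup product of Kummer classes gives an isomorphism $K_2(L)/p^n\cong H^2(G_L,\mu_{p^n}^{\otimes2})$ ([Merkurjev-Suslin]). If $\mu_{p^n}\subset L$, this group is identified with $\operatorname{Br}(L)[p^n]$, and symbols correspond to cyclic algebras.

- If $\mu_p\subset L$, then $\{t,y\}=0$ in $K_2(L)/p$ if and only if $y$ is a norm from $L[W]/(W^p-t)$. Every class split by $L(t^{1/p})$ has the form $\{t,y\}$ ([Gille-Szamuely], §4.7).

**In §§1–4 we assume $(*)$, and $X=\operatorname{Spec}A$ is as in Theorem A.**

## §1. Geometrically two-step nilpotent fundamental groups

Let $s:G_K\to\Pi^{[2]}$ be a section. Here we extract the only information about $s$ that will be used.

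For $L/K$ finite, put $A_L=A\otimes_KL$ and $\Pi_L=\pi_1(X_L)$. The Kummer class of $f\in A_L^\times$ in $H^1(\Pi_L,\mu_{p^n})$ comes from $\Pi_L/\Delta^{(1)}$. Pulling it back by $s$ gives a homomorphism
$$\chi=\chi_{L,n}:A_L^\times\longrightarrow H^1(G_L,\mu_{p^n})=L^\times/L^{\times p^n}.$$
It depends only on the conjugacy class of the section of $\Pi^{[1]}$ induced by $s$.

**Proposition 1.1.** *(i) On $L^\times$, the map $\chi$ is the natural projection. The maps $\chi_{L,n}$ are compatible with enlarging $L$, with lowering $n$, and with the action of $G_K$.*

*(ii) If $f$ and $1-f$ lie in $A_L^\times$, then $\{\chi(f),\chi(1-f)\}=0$ in $K_2(L)/p^n$.*

*Proof.* Part (i) is the functoriality of Kummer classes. For the Galois action, note that $\sigma\in G_K$ acts on cohomology through conjugation by any lift, for instance $s(\sigma)$.

For (ii), let $a,b$ be Kummer cocycles of $f$ and $1-f$. In the finite étale algebra $A_L[W]/(W^{p^n}-f)$, the element $f$ is a $p^n$-th power and $1-W$ has norm $1-f$. By the projection formula, $a\cup b$ vanishes in $H^2_{\text{ét}}(X_L,\mu_{p^n}^{\otimes2})$. The group $H^2(\Pi_L,\mu_{p^n}^{\otimes 2})$ injects into this one, by the Hochschild–Serre spectral sequence of the universal cover. So there is a continuous cochain $c$ on $\Pi_L$ with
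$$c(gh)=c(g)+g\,c(h)+a(g)\otimes g\,b(h).\tag{1.1}$$

Let $\mathcal H=\mu_{p^n}\times\mu_{p^n}\times\mu_{p^n}^{\otimes2}$, with the group law
$$(a,b,c)(a',b',c')=(a+a',\,b+b',\,c+c'+a\otimes b').$$
This is a $p$-group of class two. By (1.1), the three cochains define a homomorphism $\Pi_L\to\mathcal H\rtimes G_L$ which sends $\Delta$ into $\mathcal H$. They therefore factor through $\Pi_L/\Delta^{(2)}$. Pulling (1.1) back by $s$ shows that $\chi(f)\cup\chi(1-f)=0$. The Merkurjev–Suslin theorem gives (ii). ∎

## §2. Differentials attached to a section

We keep $s$, and fix a finite extension $L/K$ and an integer $n\ge1$. Let $A^\circ$ be the closed unit ball of $A$, and put
$$R=\mathcal O_K+pA^\circ,\qquad R_L=R\otimes_{\mathcal O_K}\mathcal O_L\subset A_L,\qquad U=R_L\cap A_L^\times .$$
There is a finite free $\mathcal O_K$-submodule of $\mathcal O_L$ containing $p^j\mathcal O_L$ for some $j$. Hence $R_L$ and $A^\circ\otimes\mathcal O_L$ are $p$-adically complete. In particular, $\exp$ and $\log$ are inverse isomorphisms between $p^jR_L$ and $1+p^jR_L$ for $j\geq2$.

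Every element of $R_L$ has the form $t+(1+pa)$ with $t\in\mathcal O_L$ and $a\in A^\circ\otimes\mathcal O_L$. So $U$ generates $R_L$ as an additive group.

Define a biadditive pairing
$$p^2R_L\times A_L^\times\to K_2(L)/p^n,\qquad (a,f)=\{\chi(\exp a),\chi(f)\},$$
and an ideal of $R_L$,
$$I_{L,n}=\{b\in R_L:\ (p^7ab,y)=0\ \text{ for all }a\in R_L,\ y\in L^\times\}.$$

The goal of this section is the following statement. What matters about the exponent $14$ is that it is independent of $L$ and $n$.

**Proposition 2.1 (Approximate values of functions).** *For every $b\in R_L$ there is $\lambda\in\mathcal O_L$ with $(p^{14}b-\lambda)^2\in I_{L,n}$.*

The proof uses four lemmas.

**Lemma 2.2.** *Put $Z=p^6R_L\cap A_L^\times$.*

*(i) We have $(z,z)=0$ for all $z\in Z$.*

*(ii) If $\sum n_iu_i=0$ with $n_i\in\mathbb Z$ and $u_i\in U$, then $\sum n_i(p^7au_i,u_i)=0$ for all $a\in R_L$.*

*Proof.* (i) Let $\Theta$ be the subgroup generated by the elements $(z,z)$, $z\in Z$. For $z\in Z$, Proposition 1.1(ii) gives $(\log(1-z),z)=0$. Thus
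$$(z,z)=-\sum_{m\ge2}(z^m/m,\,z).$$
The sum is finite, because the pairing vanishes on $p^{n+2}R_L\times A_L^\times$.

For $m\ge2$ put $q=pm^2$ and $w=z^m/q^2$. Since $v(m)\le m-1$, we have $6m-2v(q)\ge 2m+2\ge6$. So $w$ and $qw$ lie in $Z$. Using $q^2w=(qw)^2w^{-1}$, we obtain
$$(z^m/m,\,z)=(z^m/m^2,\,z^m)=p\,(qw,\,q^2w)=p\big(2(qw,qw)-q(w,w)\big).$$
Hence $\Theta=p\Theta$. As $p^n\Theta=0$, we get $\Theta=0$.

(ii) For $z\in Z$ we have $zu_i\in Z$, so $(zu_i,u_i)=-(zu_i,z)$ by (i). Therefore
$$\sum n_i(zu_i,u_i)=-\Big(z\sum n_iu_i,\ z\Big)=0.$$
Finally, $p^7a=p^6(1+pa)-p^6$ is a difference of two elements of $Z$. ∎

Consider the additive map
$$E:R_L\otimes_{\mathbb Z}A_L^\times\to K_2(L)/p^n,\qquad a\otimes f\mapsto(p^7a,f).$$
Let $M$ be the quotient of $R_L\otimes_{\mathbb Z} A_L^\times$ by the largest $R_L$-submodule contained in $\operatorname{Ker}E$. Then $E$ is defined on $M$, and $p^nM=0$. Write $\mathrm{dlog}f\in M$ for the class of $1\otimes f$. Let $M_0\subset M$ be the **$\mathcal O_L$-submodule** generated by the elements $\mathrm{dlog}\,y$, $y\in L^\times$.

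If $y\in L^\times$ represents $\chi(f)$, then $\mathrm{dlog}f=\mathrm{dlog}\,y$. Hence
$$\mathrm{dlog}(A_L^\times)\subset M_0,\qquad M=R_LM_0,\qquad I_{L,n}=\operatorname{Ann}_{R_L}(M).\tag{2.1}$$

**Lemma 2.3.** *There is a derivation $d:R_L\to M$ with $du=u\,\mathrm{dlog}\,u$ for $u\in U$. The derivation $\delta=p^2d$ satisfies*
$$\delta a=\mathrm{dlog}\exp(p^2a)\in M_0,\qquad E(\delta a)=0\qquad(a\in R_L).$$

*Proof.* By Lemma 2.2(ii), the formula for $du$ extends to an additive map on $R_L$. The Leibniz rule holds on $U$, hence on $R_L$. Since $d$ kills $\mathbb Z$, we have
$$\mathrm{dlog}(-1)=0,\qquad p\,\mathrm{dlog}\,p=0.\tag{2.2}$$

The coefficients $p^{2m}/m!$ lie in $\mathbb Z_{(p)}$ and tend to $0$, and $d$ kills $p^nR_L$. So we may differentiate the series $\exp(p^2a)$ term by term. This gives $\mathrm{dlog}\exp(p^2a)=p^2da$, which lies in $M_0$ by (2.1).

For $u\in U$, Lemma 2.2(i) applied to $p^7u$ gives
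$$E(du)=(p^7u,u)=-7(p^7u,p)=-7E(u\,\mathrm{dlog}\,p).$$
By (2.2) this is killed by $p$. Hence $E\circ\delta=0$. ∎

All exterior powers below are taken over $\mathcal O_L$.

**Lemma 2.4.** *Let $b\in R_L$. Multiplication by $p^{12}b$ induces an endomorphism $T$ of $M_0$, and $\omega\wedge T\omega=0$ in $\bigwedge^2M_0$ for every $\omega\in M_0$.*

*Proof.* We first check that $\{t,y\}\mapsto\mathrm{dlog}\,t\wedge\mathrm{dlog}\,y$ defines a homomorphism
$$\rho:K_2(L)/p^n\to\textstyle\bigwedge^2M_0 .$$
For $t\in\mathcal O_L\setminus\{0,1\}$ we have $t\,\mathrm{dlog}\,t+(1-t)\,\mathrm{dlog}(1-t)=0$, and one of $t$, $1-t$ is a unit. So $\mathrm{dlog}\,t\wedge\mathrm{dlog}(1-t)=0$. The case $t\notin\mathcal O_L$ follows from $1-t=-t(1-t^{-1})$ and (2.2).

For $a,a'\in R_L$, Lemma 2.3 gives
$$\rho E(a\,\delta a')=\rho\{\chi\exp(p^7a),\chi\exp(p^2a')\}=p^5\,\delta a\wedge\delta a' .$$
Let $t,y\in\mathcal O_L$, and apply $\rho E$ to the identity $t\,\delta(by)+b\,\delta(ty)+y\,\delta(bt)=2\delta(bty)$. The result is
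$$p^5\big(\delta t\wedge\delta(by)+\delta b\wedge\delta(ty)+\delta y\wedge\delta(bt)\big)=0 .$$
The element $b\,\delta y=\delta(by)-y\,\delta b$ lies in $M_0$, and so does $b\,\delta t$. When we expand by the Leibniz rule, the terms containing $\delta b$ cancel. This leaves
$$p^5\big(\delta t\wedge (b\,\delta y)+\delta y\wedge (b\,\delta t)\big)=0.\tag{2.3}$$
Let $M_1$ be the $\mathcal O_L$-span of $\delta(\mathcal O_L)$. Then $bM_1\subset M_0$. By (2.3) and bilinearity, $2p^5\,\omega\wedge b\omega=0$ for all $\omega\in M_1$.

Any $y\in L^\times$ can be written $p^jy'$ with $0\le v(y')<1$. By (2.2), $p^3\mathrm{dlog}\,y=(p/y')\,\delta y'$. So $p^3M_0\subset M_1$. It follows that $p^3bM_0\subset M_0$, and that $2\,\omega\wedge p^{11}b\omega=0$ for all $\omega\in M_0$. Since $2$ divides $p$ in $\mathbb Z_{(p)}$, the lemma follows. ∎

**Lemma 2.5.** *Let $P$ be an $\mathcal O_L$-module killed by a power of $p$. Let $T$ be an endomorphism of $P$ with $\omega\wedge T\omega=0$ for all $\omega\in P$. Then $(p^2T-\lambda)^2=0$ for some $\lambda\in\mathcal O_L$.*

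*Proof.* We may assume $P\ne0$. Let $m$ be minimal with $p^mP=0$, and choose $\omega$ with $p^{m-1}\omega\neq0$.

**Claim.** *If $\omega\wedge\omega'=0$, then $p\omega'\in\mathcal O_L\omega$.*

The module $P$ is a filtered colimit of finitely presented $\mathcal O_L/p^m$-modules, and $\bigwedge^2$ commutes with filtered colimits. So it suffices to prove the Claim for a finitely presented module. As $\mathcal O_L$ is a valuation ring, such a module has the form $\bigoplus_i\mathcal O_L/a_i$ with $a_i\mid p^m$.

Some coordinate $\omega_i$ of $\omega$ satisfies $v(p^{m-1}\omega_i)<v(a_i)$. Let $\ell$ be the linear form with values in $\mathcal O_L/p^m$ given by $p^m/a_i$ times the $i$-th coordinate. Then $\ell(\omega)$ divides $p$. Contracting $\omega\wedge\omega'=0$ with $\ell$ gives $\ell(\omega)\omega'=\ell(\omega')\omega$, which proves the Claim.

By the Claim, $pT\omega=\mu\omega$ for some $\mu\in\mathcal O_L$. Put $T'=pT-\mu$. Then $T'\omega=0$, and $\omega'\wedge T'\omega'=0$ for all $\omega'\in P$. Polarising, we get $\omega\wedge T'\omega'=-\omega'\wedge T'\omega=0$. The Claim gives $pT'\omega'\in\mathcal O_L\omega$, hence $pT'^2=0$. Take $\lambda=p\mu$. ∎

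*Proof of Proposition 2.1.* By Lemmas 2.4 and 2.5, $(p^{14}b-\lambda)^2$ kills $M_0$ for some $\lambda\in\mathcal O_L$. Now apply (2.1). ∎

## §3. Symbols of principal units

We now use the hypothesis $\operatorname{cd}_p(G_K)\geq2$ to show that the constants in $I_{L,n}$ are small.

**Lemma 3.1.** *There is a finite Galois extension $L_0/K$ containing $\mu_{p^4}$ such that $K_2(L)/p\ne0$ for every finite Galois extension $L/K$ containing $L_0$.*

*Proof.* Since $-1$ is a sum of squares in $\mathbb Q_p\subset K$, the group $G_K$ is torsion free. Its open subgroups therefore have the same $p$-cohomological dimension as $G_K$ ([Serre2]). So a Sylow $p$-subgroup of $G_{K(\mu_{p^4})}$ has non-zero $H^2(-,\mathbb Z/p)$. Hence $\operatorname{Br}(K')[p]\ne0$ for some finite extension $K'/K(\mu_{p^4})$. Let $L_0$ be the Galois closure of $K'/K$.

For $L$ as in the statement, $L/K'$ is an extension of degree prime to $p$ followed by cyclic extensions of degree $p$. The first step is injective on $\operatorname{Br}[p]$.

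Consider a later step $F'=F(t^{1/p})$, and suppose $\operatorname{Br}(F')[p]=0$. Then every class in $\operatorname{Br}(F)[p]$ has the form $\{t,y\}$. The norm of $t^{1/p}$ is $\pm t$, and $-1$ is a $p$-th power in $F$. So $\{t,y\}=\operatorname{cor}\{t^{1/p},y\}=0$. Thus the non-vanishing of $\operatorname{Br}[p]$ passes from $F$ to $F'$. ∎

Let $\zeta$ be a primitive $p^4$-th root of unity. Put $\varpi=\zeta-1$ and $\varepsilon=v(\varpi)=1/(p^3(p-1))$. Then
$$1-p\varepsilon\ge(p^2-1)\varepsilon.\tag{3.1}$$

**Lemma 3.2.** *Let $L/K$ be finite, with $\mu_{p^4}\subset L$ and $K_2(L)/p\neq0$. Then $\{u,y\}\ne0$ in $K_2(L)/p$ for some $u\in V=1+\varpi\mathcal O_L$ and some $y\in L^\times$.*

*Proof.* Suppose that $\{V,L^\times\}=0$. We show that every symbol $\{t,y\}$ vanishes modulo $p$. Multiplying $t$ by a power of $\varpi^p$, we may assume $0\le v(t)<p\varepsilon$.

The monic polynomial
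$$g(W)=\varpi^{-p}\big((1+\varpi W)^p-(1+\varpi^pt)\big)$$
is congruent to $W^p-t$ modulo $p\varpi^{1-p}$. Since $\{1+\varpi^pt,y\}=0$, the element $y$ is a norm from $L[W]/(g)$. After multiplying $y$ by a $p$-th power, we may assume that it is the norm of a polynomial $a\in\mathcal O_L[W]$ of degree less than $p$ which has a unit coefficient.

Let $y'$ be the norm of $a$ from $L[W]/(W^p-t)$. The congruence between the two monic polynomials gives
$$v(y-y')\ge1-(p-1)\varepsilon .$$

*Case 1: $v(y')\le1-p\varepsilon$.* Then $y/y'\in V$, so $\{t,y\}=\{t,y'\}=0$.

*Case 2: $v(y')>1-p\varepsilon$.* Here $a$ is not constant. Over $\bar K$, write $a$ as a product of at most $p-1$ factors $\beta_j-\alpha_jW$ with $\min(v(\alpha_j),v(\beta_j))=0$. Then $y'=\prod_j(\beta_j^p-\alpha_j^pt)$.

By (3.1), some factor has valuation greater than $(p+1)\varepsilon$. For this $j$, the element $\alpha_j$ is a unit, and the root $\gamma=\beta_j/\alpha_j$ of $a$ satisfies $v(\gamma^p/t-1)>\varepsilon$. Taking the norm from $L(\gamma)$ gives $t^{[L(\gamma):L]}\in V\cdot L^{\times p}$. As $[L(\gamma):L]<p$, we again get $\{t,y\}=0$. ∎

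Fix $L_0$ as in Lemma 3.1, independently of $A$ and $s$. For $n\ge1$ put
$$L_n=L_0(\mu_{p^n}),\qquad R_n=R_{L_n},\qquad I_n=I_{L_n,n}.$$
Each $L_n/K$ is Galois, and $[L_{n+1}:L_n]$ divides $p$.

**Proposition 3.3.** *(i) The ideal $I_n$ is stable under $G_K$.*

*(ii) We have $p\,(I_{n+1}\cap R_n)\subset I_n$.*

*(iii) There is an integer $r$, depending only on $p$, such that $v(\lambda)>n-r-1$ for all $n>r$ and all $\lambda\in I_n\cap\mathcal O_{L_n}$.*

*Proof.* Part (i) follows from Proposition 1.1(i).

For (ii), let $b\in I_{n+1}\cap R_n$, $a\in R_n$ and $y\in L_n^\times$. The element $(p^7ab,y)$ of $K_2(L_n)/p^n$ vanishes in $K_2(L_{n+1})/p^n$. By corestriction it is killed by $p$.

For (iii), choose $r$ with $(1+\varpi\mathcal O_{\bar K})^{p^r}\subset1+p^7\mathcal O_{\bar K}$. Take $u,y\in L_n$ as in Lemma 3.2. In $\operatorname{Br}(L_n)[p^n]$, the class $p^{n-1}\{u,y\}$ is that of the cyclic algebra of degree $p$ attached to $u,y$. So it is non-zero.

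Write $u^{p^r}=\exp(p^7a)$ with $a\in\mathcal O_{L_n}$. Then
$$(p^7a\,p^{n-r-1},y)=p^{n-1}\{u,y\}\ne0.$$
Hence $p^{n-r-1}\notin I_n$, and no element of $I_n\cap\mathcal O_{L_n}$ divides $p^{n-r-1}$. ∎

## §4. Rational points attached to sections

We combine §2 and §3 to prove Theorem C, and then deduce Theorems A and B.

**Theorem 4.1.** *To each section $s$ of $\Pi^{[2]}\to G_K$ one can attach a point $x(s)\in X(K)$, with the following properties.*

*(i) The point $x(s)$ depends only on the conjugacy class of the induced section of $\Pi^{[1]}$.*

*(ii) Let $f:A\to A'$ be a bounded homomorphism of Banach $K$-algebras with geometrically connected spectra. If $s$ is induced by a section $s'$ for $A'$, then $x(s)$ is the image of $x(s')$.*

*(iii) We have $x(s_x)=x$ for every $x\in X(K)$.*

*Proof.* Call a sequence $(b_n)\in\prod_{n\geq1} R_n$ **negligible** if there is $j\ge1$ with $(pb_n)^j\in I_n$ for all $n$. The negligible sequences form an ideal. It is $G_K$-stable by Proposition 3.3(i). By Proposition 3.3(iii), a negligible sequence of constants $\lambda_n\in\mathcal O_{L_n}$ tends to $0$.

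Let $B$ be the set of $b\in R$ for which there are $\lambda_n\in\mathcal O_{L_n}$ with $(b-\lambda_n)$ negligible. It is an $\mathcal O_K$-subalgebra of $R$. By Proposition 2.1 it contains $p^{14}R$, so $B[1/p]=A$.

**Claim.** *For $b\in B$, any such sequence $(\lambda_n)$ converges to an element $\varphi(b)\in\mathcal O_K$ which depends only on $b$.*

Let $P_n\in\mathcal O_{L_n}[W]$ be the characteristic polynomial of $\lambda_{n+1}$ for the extension $L_{n+1}/L_n$. The element $P_n(b)\in R_n$ is a multiple of $b-\lambda_{n+1}$ in $R_{n+1}$. By Proposition 3.3(ii), the sequence $(P_n(b))$ is negligible.

Since $P_n(b)\equiv P_n(\lambda_n)$ modulo $(b-\lambda_n)R_n$, the sequence $(P_n(\lambda_n))$ is negligible too. Hence
$$|\lambda_n-\lambda_{n+1}|^{[L_{n+1}:L_n]}=|P_n(\lambda_n)|\longrightarrow0 .$$
The exponents are at most $p$, so $(\lambda_n)$ converges in the completion $C$ of $\bar K$.

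Two choices of $(\lambda_n)$ differ by a negligible sequence of constants, so they have the same limit. For $\sigma\in G_K$, the sequence $(\sigma\lambda_n)$ is another choice. The limit therefore lies in $C^{G_K}$, which equals $K$ by the Ax–Sen–Tate theorem ([Ax]). This proves the Claim.

Because the negligible sequences form an ideal, $\varphi:B\to\mathcal O_K$ is an $\mathcal O_K$-algebra homomorphism. Inverting $p$ gives the point $x(s):A\to K$. The construction depends only on the maps $\chi$, which gives (i).

For (ii), suppose first that $f$ does not increase norms. Then $f(R_n)\subset R'_n$ and $\chi=\chi'\circ f$. So $b\in R_n$ lies in $I_n$ whenever $f(b)\in I'_n$. If $b\in p^{14}R$ and $(f(b)-\lambda_n)$ is negligible, it follows that $(b-\lambda_n)$ is negligible. Thus $\varphi(b)=\varphi'(f(b))$.

In general, give $A$ the equivalent norm $\max(\|a\|,\|f(a)\|)$. Then apply the case just treated both to $f$ and to the identity map to $A$ with its original norm.

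Part (iii) is (ii) for the homomorphism $x:A\to K$. ∎

**Example 4.2 (Class one is not enough).** Let $k/\mathbb Q_p$ be finite with residue field $\mathbb F_q$. Let $X$ be the smooth affinoid curve defined by $|t|\le1$ and $|t^q-t|=1$. It is geometrically connected and has no $k$-point. It has points over the unramified extensions of degrees $2$ and $3$.

The class of the extension of $G_k$ by $\Delta^{\rm ab}$ lies in the continuous cohomology group $H^2(G_k,\Delta^{\rm ab})$. By restriction and corestriction it is killed by $2$ and by $3$, so it is zero. The geometrically abelian fundamental group therefore splits, and so does $\Pi^{[1]}$.

**Theorem 4.3 (Liftable sections are geometric).** *Let $N\subset\Delta$ be a closed normal subgroup of $\Pi$.*

*(i) A section of $\Pi/N\to G_K$ is geometric if and only if it lifts to a section of $\Pi/N^{(2)}\to G_K$.*

*(ii) If $N\subset\Delta^{(1)}$, then distinct points of $X(K)$ give non-conjugate sections of $\Pi/N$.*

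*Proof.* Part (ii) follows from Theorem 4.1(i) and (iii). In (i), a geometric section lifts to $\Pi$ itself.

Conversely, let $s$ be a section of $\Pi/N$ with a lift $\tilde s$ to $\Pi/N^{(2)}$. Let $S\subset\Pi$ be the inverse image of $s(G_K)$. Each open subgroup $H\supset S$ corresponds to a geometrically connected finite étale cover $X_H\to X$. This cover is again the spectrum of a Banach algebra.

Since $N\subset H\cap\Delta$, we have $N^{(2)}\subset(H\cap\Delta)^{(2)}$. So $\tilde s$ induces sections of the groups $\pi_1(X_H)^{[2]}$, compatibly as $H$ varies. Theorem 4.1 gives a **compatible** system of points $x_H\in X_H(K)$. Put $x=x_\Pi$.

The geometric fibre of $X_H$ over $x$ is $\Pi/H$, with $G_K$ acting through $s_x$. The points $x_H$ thus define a fixed point of $s_x(G_K)$ in $\varprojlim\Pi/H=\Pi/S$. As $\Pi=\Delta S$, this fixed point is $gS$ for some $g\in\Delta$. Then $g^{-1}s_x(G_K)g\subset S$, which means that $g^{-1}s_xg=s$ modulo $N$. ∎

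**Corollary 4.4.** *Theorem A holds.*

*Proof.* Let $N$ be the kernel of the map from $\Delta$ to its maximal pro-$\Sigma$ quotient. Since $p\in\Sigma$, we have $N\subset\Delta^{(1)}$. The group $\Delta/N^{(2)}$ is pro-$\Sigma$, so $N^{(2)}=N$. Now apply Theorem 4.3. The full fundamental group is the case where $\Sigma$ contains all primes. ∎

**Corollary 4.5.** *Theorem B holds.*

*Proof.* By Theorem A, $s=s_x$ for some $x\in X(K)$. This gives (ii).

For (i), a regular system of parameters $t_1,\dots,t_d$ at $x$ defines a valuation of $\operatorname{Frac}A$ centred at $x$, with value group $\mathbb Z^d$ and residue field $K$. Its decomposition group maps onto a conjugate of $s_x(G_K)$ in $\Pi$. The projection of this decomposition group to $G_K$ is split by choosing compatible roots of all orders of the $t_i$. A conjugate of this splitting lifts $s$. ∎

**Remark 4.6.** For $N=\Delta^{(1)}$, Theorem 4.3 asks for more than a lift to $\Pi^{[2]}$. We do not claim that a section $s$ of $\Pi^{[2]}$ agrees with $s_{x(s)}$, even in $\Pi^{[1]}$.

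## §5. Fields of small cohomological dimension

In this section $(*)$ fails, and $K$ may have any characteristic. Let $\kappa$ be its residue field. When $p=0$, "pro-$p$" means trivial. Every homomorphism from $G_K$ to a profinite group then lifts along any surjection with pro-$p$ kernel ([Serre1], I.3.4, Proposition 16).

Let $F$ be the completion of $K(t)$ for the Gauss norm.

**Lemma 5.1.** *For every $c\in K^\times$ there is a section of $G_F\to G_K$ which pulls the Kummer class of $t$ back to that of $c$, modulo $\ell$-th powers, for all primes $\ell\ne p$.*

*Proof.* The map $G_F\to G_K$ is surjective. The henselian field $FK^{\rm sep}$ has divisible value group and residue field $\bar\kappa(t)$, so its inertia group is pro-$p$. Hence
$$G_F\longrightarrow G_K\times_{G_\kappa}G_{\kappa(t)}\tag{5.1}$$
is surjective with pro-$p$ kernel.

The tame quotient of $G_{\kappa((t))}$ is $\big(\prod_{\ell\ne p}\mathbb Z_\ell(1)\big)\rtimes G_\kappa$, the first coordinate being the Kummer cocycle of $t$. The Kummer cocycle of $c$ defines a homomorphism from $G_K$ to this group. Lift it to $G_{\kappa((t))}$ and map it to $G_{\kappa(t)}$. Together with the identity of $G_K$, this gives a homomorphism to the target of (5.1). Any lift to $G_F$ is a section as required. ∎

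**Theorem 5.2.** *Theorem D holds.*

*Proof.* For $a\in\mathcal O_K$, let $X_a\cong X_0$ be the circle $|t-a|=1$. Its affinoid algebra lies in $F$. So a section $s$ from Lemma 5.1 induces a section $s^a$ of $\pi_1(X_a)$ for every $a$.

Suppose that all sections for $X_0$ are geometric; otherwise both assertions hold. Then $s^a$ comes from a point $y_a\in\mathcal O_K$ with $|y_a-a|=1$. Put $y=y_0$ and $y'=y_{y}$. All the $s^a$ induce the same section for the closed unit disc $D$. Therefore
$$|y-y'|=1,\qquad s_y\text{ and }s_{y'}\text{ are conjugate in }\pi_1(D).\tag{5.2}$$

(i) Choose $\pi\in K$ with $0<|\pi|<1$. The map $t\mapsto1+\pi t$ embeds $D$ in $X_0$. By (5.2), two distinct points of $X_0(K)$ have conjugate sections.

(ii) There are three cases.

*Case 1: $|K^\times|$ is not $\ell$-divisible for some prime $\ell\ne p$.* In Lemma 5.1 choose $c$ with $|c|\notin|K^\times|^\ell$. A geometric section for $X_0$ pulls $t$ back to the class of a unit. So $s^0$ is not geometric, contrary to our supposition.

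*Case 2: $G_\kappa\ne1$.* Choose a non-trivial homomorphism $G_\kappa\to\mathrm{SL}_m(\mathbb F_p)$. Since $H^1(\kappa,\mathrm{SL}_m)=1$, the corresponding torsor is the fibre of the Lang cover $\mathrm{SL}_m\to\mathrm{SL}_m$ over some $g\in\mathrm{SL}_m(\kappa)$.

As $g$ is a product of elementary matrices, there is a morphism $\mathbb A^1_\kappa\to\mathrm{SL}_m$ sending the reductions of $y$ and $y'$ to $1$ and $g$. Pull back the Lang cover, and lift it to a finite étale cover of $\mathcal O_K\langle t\rangle$. The resulting cover of $D$ splits completely over $y$ but not over $y'$. This contradicts (5.2).

*Case 3: neither of the above.* Then $G_K$ equals its wild inertia group. It is a pro-$p$ group with $\operatorname{cd}_p\le1$, hence projective. So every geometrically connected affinoid has a section, and it suffices to find a smooth such curve without rational points.

By the theorem of Frey and Prestel, a henselian field which is not separably closed is not pseudo algebraically closed, and the latter property can be tested on curves ([Fried-Jarden], §§11.2 and 11.5). So there is a smooth geometrically connected affine $K$-curve $Y$ with $Y(K)=\emptyset$.

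Choose a finite morphism $f:Y\to\mathbb A^1_K$. The affinoids $\{|f|\le r\}$, $r\in|K^\times|$, exhaust $Y^{\rm an}$. Over the completion of $\bar K$, each of their connected components maps onto the disc of radius $r$, so it meets the finite set $f^{-1}(0)$. Since $Y^{\rm an}$ is geometrically connected, this finite set lies in a single component when $r$ is large. For such $r$, the affinoid $\{|f|\le r\}$ is geometrically connected and has no $K$-point. ∎
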